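\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=2pt,topsep=5pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ES}{E_{S_\infty}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\id}{id}

\title[Conjugacy for minimal diffeomorphisms]{Conjugacy of minimal diffeomorphisms\\is not Borel}
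\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that topological conjugacy of minimal $C^\infty$ diffeomorphisms of the two-torus is complete analytic. On the five-manifold $\T^2\times\SO(3)$, we reduce isomorphism of countable graphs to conjugacy of minimal $C^\infty$ diffeomorphisms. Both results come from encoding countable subsets of a space on which a profinite group acts. Each point of the subset is represented by a family of arcs inserted in one fixed distal system. The resulting diffeomorphism does not depend, up to conjugacy, on the order of insertion. In the other direction, every conjugacy is approximated by words of bounded length at each finite stage, and these words recover an element of the profinite group.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed smooth manifold, and let $\Diff^\infty(M)$ be its Polish group of $C^\infty$ diffeomorphisms. The diffeomorphisms all of whose orbits are dense are called \emph{minimal}; they form a $G_\delta$ subset $\Min^\infty(M)$. We write $T\cong T'$, and say that $T$ and $T'$ are \emph{conjugate}, when $\Phi T=T'\Phi$ for a homeomorphism $\Phi$ of $M$. On the circle $\T=\R/\Z$, Poincar\'e's theory classifies minimal diffeomorphisms by the rotation number up to sign. We show that in dimension two conjugacy is no longer even a Borel relation.

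For equivalence relations $E,F$ on standard Borel spaces, $E\leq_BF$ means that some Borel map $f$ satisfies
\[
 x\mathrel Ex'\quad\Longleftrightarrow\quad f(x)\mathrel Ff(x').
\]
An analytic set is \emph{complete analytic} if every analytic set is its preimage under a Borel map. Such a set is not Borel. Let $\ES$ be the universal orbit equivalence relation of Borel actions of the infinite symmetric group. We use two classical benchmarks.

\begin{proposition}\label{prop:benchmarks}
The trees on $\N$ that have an infinite branch form a complete analytic set \cite[Section~27.A]{Kechris}. Isomorphism of graphs on $\N$ is Borel bireducible with $\ES$, and is complete analytic as a set of pairs \cite{FS,Gao}.
\end{proposition}

Conjugacy on $\Min^\infty(M)$ is analytic, since its definition has a single existential quantifier over the homeomorphism group. The classification of minimal diffeomorphisms of $\T^2$ is among the problems raised in Foreman's survey \cite{Foreman}. The lower bounds obtained so far, which we recall below, are Borel equivalence relations. They leave open whether conjugacy is itself Borel, and whether it is as complicated as graph isomorphism on any closed manifold. We settle both questions.

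\begin{theorem}\label{thm:torus}
For every $d\geq2$, conjugacy is a complete analytic subset of $\Min^\infty(\T^d)^2$. The reduction takes its values in pairs of uniquely ergodic diffeomorphisms.
\end{theorem}

\begin{theorem}\label{thm:graphs}
The relation $\ES$ is Borel reducible to conjugacy on $\Min^\infty(\T^2\times\SO(3))$.
\end{theorem}

In particular, there is no Borel assignment of complete invariants to minimal diffeomorphisms of $\T^2$, whatever Borel equivalence relation is used to compare the invariants. The conclusions pass at once to minimal homeomorphisms of the same manifolds. As far as we know, they are new in that setting as well.

\subsection{Earlier bounds on manifolds}

Without minimality, Foreman and Gorodetski prove that conjugacy of diffeomorphisms is complete analytic in dimension at least five \cite{FG}. The closest results for minimal systems are due to Peng. Let $E_0$ be eventual equality of binary sequences, and let $E_{c_0}$ relate two sequences in $[0,1]^{\N}$ when their difference tends to zero.

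\begin{proposition}\label{prop:peng}
The relation $E_0$ is Borel reducible to conjugacy on $\Min^\infty(\T^2)$ \cite{PengDiffeo}. The relation $E_{c_0}$ is Borel reducible to conjugacy of minimal homeomorphisms of $\T^2$ \cite{PengTorus}.
\end{proposition}

The second statement rules out classification of minimal torus homeomorphisms by countable structures. Since $E_0$ and $E_{c_0}$ are Borel, neither statement decides whether the set of conjugate pairs is Borel.

\subsection{Minimal systems on other spaces}

Much more is known when the phase space need not be a manifold. The first assertion below is due to Deka, Garc\'ia-Ramos, Kasprzak, Kunde and Kwietniak, and the other two to Dai, Deng, Shi, Wu and Yang.

\begin{proposition}\label{prop:other-spaces}
Conjugacy of minimal homeomorphisms of the Cantor space is complete analytic \cite{DGKKK}, and it is Borel bireducible with $\ES$ \cite{DaiCantor}. Conjugacy of minimal homeomorphisms of arbitrary compact metrizable spaces is Borel bireducible with the universal orbit equivalence relation of Polish group actions \cite{DaiCompact}.
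\end{proposition}

These constructions use arbitrarily complicated finite groups of symmetries. A fixed closed manifold has no room for such groups: by a theorem of Mann and Su, the elementary abelian $2$-groups that act faithfully on it have bounded rank \cite{MannSu}. Smoothness is a further constraint, since each stage of a construction must be a very small perturbation of the previous one.

\subsection{Proof strategy}

We follow the scheme of \cite{DaiCantor}. There, the finite quotients of a profinite group are realized in a common family of systems. Amalgamation removes the dependence on a presentation, and an arbitrary conjugacy is analysed at finite stages. We use no theorem from that paper, but our proof has the same three parts. Carrying conjugacies by the symmetries of a fixed base system is also a feature of \cite{DaiCompact}.

Our input is a countable subset $A$ of a space on which a profinite group $P$ acts. We replace the finite quotients of $P$ by free subgroups of $\SO(3)$, or by free abelian subgroups of $\T$ when $P$ is abelian. Only a large ball in each free group is used, and its elements receive weights that decrease slowly to zero. Translation by a short word then changes all weights by a uniformly small amount. This approximate invariance takes the place of an exact finite symmetry.

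The weights control the expansion of small arcs in a fixed distal system. We use the approximation-by-conjugation method of Anosov and Katok \cite{AK}, applied to minimal diffeomorphisms by Fathi and Herman \cite{FH}. Inserting arcs in a minimal system goes back to Denjoy and, on the torus, to Rees \cite{Rees,BCL}; for smooth constructions with such semiconjugacies see \cite{BCJ}. Each point of $A$ enters at a stage determined by an enumeration of $A$. The main estimate shows that a change of enumeration moves points only inside arcs of small total length.

Section~\ref{sec:parameters} states the realization theorem and describes its two applications. Sections~\ref{sec:finite} and~\ref{sec:family} construct the diffeomorphisms. Invariance is proved in Section~\ref{sec:invariance}, and recovery in Section~\ref{sec:recovery}.

\section{Parameters and profinite actions}\label{sec:parameters}

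Let $P$ be a metrizable profinite group acting continuously, on the right, on an infinite compact metrizable zero-dimensional space $Z$. Let $\Inj(Z)$ be the Polish space of injective sequences $a=(a_m)_{m\geq1}$ in $Z$. We write $A$ and $A'$ for the sets enumerated by $a$ and $a'$.

\begin{theorem}\label{thm:realization}
Let $M=\T^2\times\SO(3)$, or let $M=\T^2$ and suppose that $P$ is abelian. There is a continuous map $a\mapsto T_a$ from $\Inj(Z)$ to $\Min^\infty(M)$ such that
\begin{equation}\label{eq:main}
 T_a\cong T_{a'}\quad\Longleftrightarrow\quad(\exists p\in P)\ Ap=A'.
\end{equation}
\end{theorem}

The next two propositions show how complicated the right-hand side can be. The first adapts the passage from trees to groups of involutions used by Foreman, Rudolph and Weiss \cite{FRW}. The second is a simple instance of a phenomenon studied by Laskowski and Ulrich \cite{LU}: a profinite group can induce every permutation of a countable family of countable dense sets.

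\begin{proposition}\label{prop:trees}
There are $P$ and $Z$, with $P$ abelian, for which the right-hand side of \eqref{eq:main} defines a complete analytic subset of $\Inj(Z)^2$.
\end{proposition}

\begin{proof}
Put $P_s=(\Z/2\Z)^{\N^s}$ for $s\geq0$, so that $P_0=\Z/2\Z$, and let $P=\prod_sP_s$. Let $Z$ be the one-point compactification of
\[
 P_0\sqcup\bigsqcup_{s\geq0}(P_s\times P_{s+1}).
\]
The group $P$ acts continuously, by translation on each summand and trivially on the added point.

For a nonempty tree $\Upsilon\subseteq\N^{<\N}$, let $W_s\leq P_s$ consist of the finitely supported vectors with support in $\Upsilon\cap\N^s$. Let $\partial:W_{s+1}\to W_s$ be the linear map sending each node to its parent. Its graph $H_s=\{(\partial v,v):v\in W_{s+1}\}$ is a countable subgroup of $P_s\times P_{s+1}$. Using the two points $0,1$ of the first summand, set
\[
 A=\{0\}\cup\bigcup_sH_s,\qquad A'=\{1\}\cup\bigcup_sH_s.
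\]
These countably infinite sets have injective enumerations that are Borel in $\Upsilon$. We have $Ap=A'$ exactly when $p_0=1$ and $(p_s,p_{s+1})\in H_s$ for all $s$. The nodes of an infinite branch give such a $p$. Conversely, for such a $p$, the root belongs to the support of $p_0$, and each node in the support of $p_s$ has a child in the support of $p_{s+1}$. Hence $\Upsilon$ has an infinite branch. Now apply Proposition~\ref{prop:benchmarks}.
\end{proof}

\begin{proposition}\label{prop:graphs}
There are $P$ and $Z$ for which graph isomorphism is Borel reducible to the right-hand side of \eqref{eq:main}.
\end{proposition}

\begin{proof}
Let $P=\prod_n\Sym(\{0,\ldots,n\})$ act coordinatewise on $Y=\prod_n\{0,\ldots,n\}$, and put $Z=Y\sqcup Y^2$. Let $Y_i$ be the countable set of sequences that are eventually equal to $i$. It is a class of the relation of eventual equality, and $P$ permutes the classes of this relation. For a graph $\Gamma$ on $\N$, put
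\[
 A_\Gamma=\bigcup_iY_i\ \cup\bigcup_{\{i,j\}\in\Gamma}Y_i\times Y_j,
\]
with an injective enumeration that is Borel in $\Gamma$. If $A_\Gamma p=A_{\Gamma'}$, then $p$ permutes the sets $Y_i$, and the induced permutation of $\N$ is an isomorphism from $\Gamma$ to $\Gamma'$. Conversely, given an isomorphism $\sigma$, choose $p_n$ to agree with $\sigma$ on $\{i\leq n:\sigma(i)\leq n\}$. Then $Y_ip=Y_{\sigma(i)}$ for every $i$, so $A_\Gamma p=A_{\Gamma'}$.
\end{proof}

Fix $P$ and $Z$ from now on. Each clopen subset of $Z$ has an open stabilizer. We can therefore write $Z=\varprojlim_{n\geq1}Z_n$, where the $Z_n$ are finite $P$-sets and the bonding maps are equivariant. We denote images in $Z_n$ by $z|n$. Choose open normal subgroups $P=U_0\supseteq U_1\supseteq\cdots$ such that $U_n$ acts trivially on $Z_n$.

We write $\|\cdot\|$ for the distance to zero in $\T$. The following standard fact lets us prescribe the phases at different stages independently.

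\begin{lemma}\label{lem:phases}
Let $m_1,m_2,\ldots$ be positive integers with $m_{n+1}\geq2m_n$, and let $\theta_0,\varphi_1,\varphi_2,\ldots\in\T$. There is $\theta\in\T$ with $\|\theta-\theta_0\|\leq1/m_1$ and $\|m_n\theta-\varphi_n\|\leq m_n/m_{n+1}$ for every $n$.
\end{lemma}

\begin{proof}
Choose $\theta_n$ within $1/(2m_n)$ of $\theta_{n-1}$ so that $m_n\theta_n=\varphi_n$. The limit $\theta$ lies within $1/m_{n+1}$ of $\theta_n$ for every $n\geq0$.
\end{proof}

\section{Finite stages and local expansions}\label{sec:finite}

We treat the two cases of Theorem~\ref{thm:realization} together. In the \emph{toral case}, $P$ is abelian and $K$ is the trivial group. In the \emph{orthogonal case}, $K=\SO(3)$. Put
\[
 L=\T\times K,\qquad M=\T\times L.
\]
We write $L$ multiplicatively, with components $u=(t(u),k(u))$, and we write points of $M$ as $(\theta,u)$. The distance between two elements of $\SO(3)$ is the angle of their quotient divided by $2\pi$. Products carry the maximum metric $d$, which is bi-invariant on $L$. The uniform distance between maps is denoted by $d_0$.

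The group $L$ acts on $M$ by the right translations $(\theta,u)\mapsto(\theta,uv)$. Translations by the central subgroup $\T\times\{1\}$ are called \emph{vertical}, and their orbits are the \emph{vertical circles}.

The construction is recursive. At stage $n\geq1$ we choose, in this order, some elements of $L$ called letters, a scale $\ell_n$, diffeomorphisms $b_{a,n}$ for $a\in\Inj(Z)$, and a rational $\alpha_n\in\T$ with denominator $q_n$ in lowest terms. Only the maps $b_{a,n}$ depend on $a$. Initially $\ell_0=1$, $\alpha_0=0$ and $q_0=1$. This section describes the first three choices, and Section~\ref{sec:family} the last.

\subsection{Twisted coordinates}

In the orthogonal case, let $c_n(\varphi)$ be the rotation through $2\pi\varphi$ about the third, second or third coordinate axis when $n\equiv1,2$ or $3\pmod4$, respectively. Put $c_n(\varphi)=1$ when $4\mid n$, and for all $n$ in the toral case. The maps $g_n(\varphi)=(\varphi,c_n(\varphi))$ are $1$-Lipschitz homomorphisms from $\T$ to $L$. Euler angles give
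\begin{equation}\label{eq:euler}
 L=g_1(\T)\,g_2(\T)\,g_3(\T)\,g_4(\T).
\end{equation}
Define
\[
 G_n(\theta)=g_1(q_0\theta)\,g_2(q_1\theta)\cdots g_n(q_{n-1}\theta),
 \qquad Q_n=q_0+\cdots+q_{n-1},
\]
with $G_0=1$. The map $G_n$ is $Q_n$-Lipschitz. The \emph{stage-$n$ coordinate} of $x=(\theta,u)$ is
\[
 u_n(x)=(t_n(x),k_n(x))=G_n(\theta)^{-1}u.
\]
Thus $t_n(x)=t(u)-Q_n\theta$ and $u_{n-1}=g_n(q_{n-1}\theta)u_n$. For $\alpha\in\T$, put
\begin{equation}\label{eq:circle-action}
 S_{n,\alpha}(\theta,u)=\bigl(\theta+\alpha,\ G_n(\theta+\alpha)G_n(\theta)^{-1}u\bigr),
 \qquad S_n=S_{n,\alpha_n}.
\end{equation}
For fixed $n$, this is a circle action that preserves $u_n$ and commutes with right translations. Since $q_n\alpha_n=0$ in $\T$, the map $S_n$ also preserves $u_{n+1}$. Equivalently,
\begin{equation}\label{eq:compatibility}
 S_{n+1,\alpha_n}=S_n.
\end{equation}

\subsection{Sites and scales}

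In the toral case, fix a sequence in $L=\T$ that is a basis of a free abelian group. In the orthogonal case, fix a dense sequence in $\{0\}\times K$ that is a basis of a free group. Almost every sequence has these properties: $\SO(3)$ contains free groups, so each nontrivial word defines a nonconstant real analytic map, and such a map takes the value $1$ only on a null set. The terms of the fixed sequence are our \emph{letters}.

At stage $n$ we take distinct, previously unused letters of two kinds. There is a letter $o_\lambda$ for each $\lambda\in Z_n$, with the sets $Z_n$ regarded as disjoint. There is also a finite set $\Sigma_n$ of letters, together with elements $\rho(s)\in U_{n-1}$, $s\in\Sigma_n$, that represent all cosets of $U_n$ in $U_{n-1}$. Let $F_n$ be generated by $\Sigma_1\cup\cdots\cup\Sigma_n$, with word length $|\cdot|$. By freeness, $\rho$ extends to a homomorphism $F_n\to P$. This is the only place where the toral case requires $P$ to be abelian.

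Put $R_n=n2^n$. Each element of $\widetilde V_n=\{o_\lambda\gamma:\lambda\in Z_n,\ \gamma\in F_n\}$ has a unique expression of the displayed form. Its \emph{label} and \emph{weight} are
\begin{equation}\label{eq:label}
 \lab(o_\lambda\gamma)=\lambda\rho(\gamma)\in Z_n,\qquad
 \omega(o_\lambda\gamma)=\max\{0,\,1-|\gamma|/R_n\}.
\end{equation}
The elements of positive weight are the \emph{sites} of level $n$. They form a finite set $V_n$.

Let $D_n$ be the finite set of products of at most $R_n+1$ letters from stages $1,\ldots,n$ and their inverses. It contains $V_n$. Choose $\ell_n>0$ so small that
\begin{gather}
 d(v,v')>100\,\ell_n\quad\text{for distinct }v,v'\in D_n,\label{eq:separation}\\
 100\,|V_n|\,\ell_n\leq2^{-n}\ell_{n-1}.\label{eq:scales}
\end{gather}
The two cases differ in one further requirement.
\begin{enumerate}[label=(\alph*)]
\item In the toral case, the letters of all stages are assigned in advance. We also take $\ell_n$ so small that distinct sites of level $n+1$ are more than $100\,\ell_n$ apart and $|V_n||V_{n+1}|\ell_n\leq2^{-n}$.
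\item In the orthogonal case, the letters of stage $n+1$ are chosen after $\ell_n$. Using density, we arrange that $d(s,1)$ and $d(o_\lambda,o_{\lambda|n})$ are less than $2^{-n-1}\ell_n$ for all $s\in\Sigma_{n+1}$ and $\lambda\in Z_{n+1}$.
\end{enumerate}

The function $k_n$ is constant on each vertical circle $C$. A site $j\in V_n$ is \emph{present} on $C$ if $d(k_n,k(j))<\ell_n$ there. In that event it determines the arc
\[
 J_n(j)=\{x\in C:\|t_n(x)-t(j)\|\leq3\ell_n\}.
\]
We suppress $C$ from this notation. By \eqref{eq:separation}, the arcs of distinct present sites of one level are disjoint. Moreover,
\begin{equation}\label{eq:present}
 j,j'\in V_n\text{ distinct and present on }C
 \quad\Longrightarrow\quad\|t(j)-t(j')\|>100\,\ell_{n-1}\qquad(n\geq2).
\end{equation}
In the toral case this is requirement (a). In the orthogonal case all sites have $t$-coordinate zero, so \eqref{eq:separation} allows at most one present site of each level.

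\subsection{The expansion maps}

Fix a smooth $3$-Lipschitz function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. An \emph{edge} of level $n\geq2$ is a pair $e=(i,j)\in\widetilde V_{n-1}\times\widetilde V_n$ with $\lab(j)|(n-1)=\lab(i)$. Its \emph{amplitude} is the smooth function
\begin{equation}\label{eq:amplitude}
 w_e=\omega(i)\,\omega(j)\,
 \chi\!\left(\frac{d(k_{n-1},k(i))}{\ell_{n-1}}\right)
 \chi\!\left(\frac{d(k_n,k(j))}{\ell_n}\right)
 \chi\!\left(\frac{\|(t_{n-1}-t(i))-(t_n-t(j))\|}{\ell_{n-1}}\right)
\end{equation}
on $M$. It vanishes unless both $i$ and $j$ are sites. It is constant on vertical circles, because $t_{n-1}-t_n=q_{n-1}\theta$.

\begin{definition}\label{def:active}
Let $a\in\Inj(Z)$ and put $\nu_0=2$. The \emph{birth time} $\nu_m$ of $a_m$ is the least integer greater than $\nu_{m-1}$ such that $a_1,\ldots,a_m$ have distinct images in $Z_{\nu_m-1}$. An edge $(i,j)$ of level $n$ \emph{belongs to} $a_m$ if $n\geq\nu_m$ and $\lab(j)=a_m|n$. It is \emph{active} for $a$ if it belongs to some $a_m$. An active edge \emph{acts} on a vertical circle if its amplitude is positive there.
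\end{definition}

The points born by time $n$ have distinct images in $Z_{n-1}$. Hence an active edge belongs to exactly one point, and
\begin{equation}\label{eq:threads}
 \text{active edges $(h,i)$ and $(i,j)$ of consecutive levels belong to the same point.}
\end{equation}

For $n\geq2$, choose a diffeomorphism $E_n$ of $\R$ such that
\[
 E_n(s)=\frac{\ell_{n-1}}{\ell_n}\,s\quad(|s|\leq\ell_n),\qquad
 E_n(s)=s\quad(|s|\geq2\ell_{n-1}),\qquad
 0<E_n'\leq\frac{\ell_{n-1}}{\ell_n}.
\]
Regard $\Delta_n(s)=E_n(s)-s$ as a real function on $\T$. It is $(\ell_{n-1}/\ell_n)$-Lipschitz, and $|\Delta_n|\leq2\ell_{n-1}$. Let $b_{a,1}=\id$. For $n\geq2$, let $b_{a,n}$ translate the point $x$ vertically by
\begin{equation}\label{eq:displacement}
 \sum_{e=(i,j)}w_e(x)\,\Delta_n\bigl(t_n(x)-t(j)\bigr),
\end{equation}
where the sum is over the edges of level $n$ that are active for $a$. We omit $a$ from the notation when it is fixed, and put $B_n=b_1\cdots b_n$ and $B_0=\id$.

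\begin{lemma}\label{lem:expansion}
The map $b_n$ is a diffeomorphism commuting with $S_{n-1}$. For $n\geq2$, the following hold on each vertical circle.
\begin{enumerate}[label=(\roman*)]
\item At every point, at most one term of \eqref{eq:displacement} is nonzero. The map $b_n$ moves points by at most $2\ell_{n-1}$, and it preserves $J_{n-1}(i)$ for every present $i\in V_{n-1}$.
\item If $j\in V_n$ is present, then either some edge $(i,j)$ acts and $b_nJ_n(j)\subseteq J_{n-1}(i)$, or $b_n$ is the identity on $J_n(j)$.
\end{enumerate}
For every $n\geq0$, the map $B_n$ is $(1/\ell_n)$-Lipschitz on each vertical circle.
\end{lemma}

\begin{proof}
Suppose that $(i,j)$ acts on the circle. Then $i$ and $j$ are present, and the last factor of \eqref{eq:amplitude} shows that the centres of their arcs are less than $\ell_{n-1}$ apart. Consequently $J_{n-1}(i)$ contains both $J_n(j)$ and the support of the corresponding term. By \eqref{eq:present}, it meets the arc of no other present site of level $n$. Distinct acting edges therefore have distinct first coordinates, and their terms are supported in disjoint arcs.

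On $J_{n-1}(i)$, in the coordinate $s=t_n-t(j)$, the map $b_n$ is
\[
 s\longmapsto(1-w_e)s+w_eE_n(s).
\]
This is a diffeomorphism of the arc, equal to the identity near its ends, with derivative at most $\ell_{n-1}/\ell_n$. Assertions (i) and (ii) follow, and multiplying the derivative bounds gives the assertion about $B_n$. The map $b_n$ is smooth and restricts to a diffeomorphism of each vertical circle, so it is a diffeomorphism of $M$. Finally, \eqref{eq:displacement} depends only on $u_{n-1}$ and $u_n$. The map $S_{n-1}$ preserves these coordinates and commutes with vertical translations, so it commutes with $b_n$.
\end{proof}

\section{A common family of diffeomorphisms}\label{sec:family}

\subsection{Passing to the limit}

Fix a complete compatible metric $d_\infty$ on $\Diff^\infty(M)$, and put
\[
 T_{a,n}=B_{a,n}S_nB_{a,n}^{-1}.
\]
By \eqref{eq:compatibility} and Lemma~\ref{lem:expansion}, the choice $\alpha_n=\alpha_{n-1}$ would give $S_n=S_{n-1}$ and $T_{a,n}=T_{a,n-1}$. The map $B_{a,n}$ depends only on $a_1|n,\ldots,a_n|n$, so it takes finitely many values. Rationals distinct from $\alpha_{n-1}$ and close to it have large denominators. We may therefore choose $\alpha_n$ so that, for all $a$,
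\begin{equation}\label{eq:choice}
 \begin{gathered}
 d_\infty(T_{a,n},T_{a,n-1})<2^{-n},\qquad d_\infty(S_n,S_{n-1})<2^{-n},\\
 \max_{0\leq r\leq q_{n-1}}d_0(S_n^r,S_{n-1}^r)<2^{-n},\qquad
 Q_n/q_n\leq2^{-n}\ell_n.
 \end{gathered}
\end{equation}
This completes the recursion. Define
\[
 S=\lim_nS_n,\qquad T_a=\lim_nT_{a,n}
\]
in $\Diff^\infty(M)$. Each map $a\mapsto T_{a,n}$ is locally constant, so $a\mapsto T_a$ is continuous. We also have
\begin{equation}\label{eq:orbits}
 d_0(S^r,S_n^r)\leq2^{-n}\qquad(0\leq r\leq q_n).
\end{equation}

\begin{lemma}\label{lem:base}
The map $S$ commutes with right translations and acts on the coordinates $(\theta,t)$ by a translation of $\T^2$. It is minimal and distal.
\end{lemma}

\begin{proof}
The first two properties hold for each $S_n$ and pass to the limit. Thus $S$ preserves differences of $\theta$-coordinates, as well as the distance between two points with the same $\theta$-coordinate. Hence it is distal.

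Fix $x\in M$ and a target point $(\theta_0,v)$. For a large multiple $n$ of $4$, use \eqref{eq:euler} to write
\[
 G_{n-4}(\theta_0)^{-1}\,v\,u_n(x)^{-1}
 =g_{n-3}(\varphi_1)\,g_{n-2}(\varphi_2)\,g_{n-1}(\varphi_3)\,g_n(\varphi_4).
\]
Lemma~\ref{lem:phases} gives $\theta$ within $1/q_{n-4}$ of $\theta_0$ such that $q_{n-4}\theta,\ldots,q_{n-1}\theta$ are within $o(1)$ of $\varphi_1,\ldots,\varphi_4$. Since $Q_{n-4}/q_{n-4}\to0$, the point $(\theta,G_n(\theta)u_n(x))$ is within $o(1)$ of $(\theta_0,v)$. It is also within $Q_n/q_n$ of $S_n^rx$ for some $0\leq r<q_n$. By \eqref{eq:orbits}, the target lies in the closure of the $S$-orbit of $x$.
\end{proof}

The next lemma represents the points of $Z$ and the elements of $P$ in the system $S$.

\begin{lemma}\label{lem:representatives}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For each $z\in Z$ there is $x_z\in M$ with $d(u_n(x_z),o_{z|n})\leq2^{-n}\ell_n$ for all $n\geq1$. In the orthogonal case its $\theta$-coordinate is zero.
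\item For each $p\in P$ there are $\gamma_n\in F_n$, $\beta_n\in L$, and a homeomorphism $\psi$ of $M$ commuting with $S$ and with vertical translations, such that for all $n\geq1$ and $x\in M$,
\[
 |\gamma_n|\leq n,\qquad\rho(\gamma_n)\in pU_n,\qquad
 u_n(\psi x)=u_n(x)\beta_n,\qquad d(\beta_n,\gamma_n)\leq2^{-n}\ell_n.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Given $p$, choose $s_n\in\Sigma_n$ recursively so that $\gamma_n=s_1\cdots s_n$ satisfies $\rho(\gamma_n)\in pU_n$.

In the orthogonal case, requirement (b) shows that $(o_{z|n})_n$ and $(\gamma_n)_n$ converge, and that their $n$th terms are within $2^{-n}\ell_n$ of the limits. Take $x_z=(0,\lim_no_{z|n})$, noting that $G_n(0)=1$. Let $\psi$ be right translation by $\lim_n\gamma_n$, and let every $\beta_n$ be this limit.

In the toral case, apply Lemma~\ref{lem:phases} with $m_n=Q_n$. Since $Q_n/Q_{n+1}\leq2^{-n}\ell_n$, we obtain $\theta_z$ and $\kappa$ such that $-Q_n\theta_z$ and $-Q_n\kappa$ are within $2^{-n}\ell_n$ of $o_{z|n}$ and $\gamma_n$, respectively. Take $x_z=(\theta_z,0)$, $\psi(\theta,t)=(\theta+\kappa,t)$ and $\beta_n=-Q_n\kappa$.
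\end{proof}

\subsection{The factor map and its fibres}

Fix $a$. Lemma~\ref{lem:expansion}(i) gives $d_0(B_n^{-1},B_{n-1}^{-1})\leq2\ell_{n-1}$. Hence $B_n^{-1}$ converges uniformly to a continuous map $\pi=\pi_a$ that sends each vertical circle onto itself, and
\begin{equation}\label{eq:factor}
 d_0(\pi,B_n^{-1})\leq3\ell_n\quad(n\geq1),\qquad\pi T_a=S\pi.
\end{equation}
The second relation is the limit of $B_n^{-1}T_{a,n}=S_nB_n^{-1}$. Call $x$ \emph{singular} if $\pi^{-1}(x)$ has more than one point, and let $\Sing_a$ be the set of singular points.

\begin{lemma}\label{lem:singular}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $x\in\Sing_a$. For all large $n$, some edge of level $n$ acts on the vertical circle through $x$. Moreover, there is $z\in A$ such that, for all large $n$, the coordinate $u_n(x)$ is within $4\ell_n$ of a site of level $n$ with label $z|n$.
\item If $z\in A$, then $x_z\in\Sing_a$.
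\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $I_n$ be the vertical arc of radius $3\ell_n$ about $x$. By \eqref{eq:factor}, $\pi^{-1}(x)\subseteq B_nI_n$. If $b_n$ is the identity on $I_n$, then $B_nI_n=B_{n-1}I_n$ has length at most $6\ell_n/\ell_{n-1}$, and this bound tends to zero. For all large $n$, therefore, some edge $(i_n,j_n)$ acts on the circle and satisfies
\[
 \|t_n(x)-t(j_n)\|\leq2\ell_{n-1}+3\ell_n\leq3\ell_{n-1}.
\]
Formula \eqref{eq:amplitude} then gives $d(u_{n-1}(x),i_n)\leq4\ell_{n-1}$. The sites $j_n$ and $i_{n+1}$ are both present, and their $t$-coordinates differ by at most $3\ell_{n-1}+4\ell_n$. They coincide by \eqref{eq:present}. By \eqref{eq:threads}, all these edges belong to a single $z\in A$, and the sites $i_{n+1}$ are as required.

For (ii), work on the vertical circle through $x_z$. For large $n$, the edge $(o_{z|(n-1)},o_{z|n})$ is active, and it has amplitude $1$ on this circle by Lemma~\ref{lem:representatives}(i). Use the real coordinate $\sigma_n=(t_n-t(o_{z|n}))/\ell_n$ on $J_n(o_{z|n})$. The definition of $E_n$ gives
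\[
 \sigma_{n-1}(b_ny)=\sigma_n(y)+\varepsilon_n\quad\text{whenever }|\sigma_n(y)|\leq1,
\]
where $\varepsilon_n$ is a constant with $|\varepsilon_n|\leq2^{2-n}$. Choose $N$ so large that this applies to all $n>N$ and $\sum_{n>N}|\varepsilon_n|\leq1/4$. Let $y^\pm$ be the points with $\sigma_N(y^\pm)=\pm1/2$. By induction on $n\geq N$, the points $B_n^{-1}B_Ny^\pm$ satisfy $|\sigma_n|\leq3/4$. They therefore converge to $x_z$, and $\pi(B_Ny^+)=\pi(B_Ny^-)=x_z$.
\end{proof}

Recall that two points are \emph{proximal} if the infimum of the distances between their simultaneous iterates is zero.

\begin{lemma}\label{lem:minimal}
For Lebesgue almost every $\theta$, no point $(\theta,u)$ is singular. The diffeomorphism $T_a$ is minimal, and two points are proximal for $T_a$ if and only if they have the same image under $\pi_a$.
\end{lemma}

\begin{proof}
If an edge $(i,j)$ of level $n$ acts on a vertical circle over $\theta$, then
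\begin{equation}\label{eq:phase-window}
 \|q_{n-1}\theta-t(i)+t(j)\|<\ell_{n-1}.
\end{equation}
The set of $\theta$ satisfying this for some pair of sites has measure at most $2\ell_{n-1}$ in the orthogonal case, and at most $2\ell_{n-1}|V_{n-1}||V_n|$ in the toral case. Both bounds tend to zero, so Lemma~\ref{lem:singular}(i) gives the first assertion.

Since $\pi$ preserves $\theta$, the points that are alone in their $\pi$-fibres are dense in $M$. A nonempty closed $T_a$-invariant set maps onto $M$, by minimality of $S$. It contains all these points and hence equals $M$.

Proximal points have the same image because $S$ is distal. Conversely, suppose that $\pi y=\pi y'$. Choose times $r$ along which $S^r\pi y$ converges to a nonsingular point $x$. Along these times, both $T_a^ry$ and $T_a^ry'$ converge to the unique point of $\pi^{-1}(x)$.
\end{proof}

\section{Independence of the presentation}\label{sec:invariance}

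We now prove the implication from right to left in \eqref{eq:main}. It splits into a change of enumeration and a translation by an element of $P$. Primes mark the objects associated with $a'$.

\begin{lemma}\label{lem:criterion}
Let $\psi$ be a homeomorphism commuting with $S$, and put $\Phi_n=B_n'\psi B_n^{-1}$. If $(\Phi_n)_n$ and $(\Phi_n^{-1})_n$ are uniformly Cauchy, then $T_a\cong T_{a'}$.
\end{lemma}

\begin{proof}
The limit $\Phi$ of $(\Phi_n)_n$ is a homeomorphism. From $(B_n')^{-1}\Phi_n=\psi B_n^{-1}$ we obtain $\pi'\Phi=\psi\pi$. Hence
\[
 \pi'\Phi T_a=\psi S\pi=S\psi\pi=\pi'T_{a'}\Phi.
\]
So $\Phi T_a$ and $T_{a'}\Phi$ agree at every $x$ for which $T_{a'}\Phi x$ is alone in its $\pi'$-fibre. Such points are dense by Lemma~\ref{lem:minimal}.
\end{proof}

A point of $A$ may be born early in one enumeration and very late in another. The two constructions then differ at many stages, and the sizes of these differences need not be summable. What matters is that the differences stay inside a family of arcs whose total length is small.

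\begin{proposition}\label{prop:enumeration}
If $A=A'$, then $T_a\cong T_{a'}$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:criterion} with $\psi=\id$. By symmetry, it suffices to show that $\Phi_n=B_n'B_n^{-1}$ is uniformly Cauchy. Fix $N\geq1$. Only finitely many points are born by time $N$ in either enumeration. Choose $n_0\geq N$ so that all of them are born by time $n_0$ in both.

Fix $x\in M$ and work on its vertical circle. Consider the family $\mathcal J$ of arcs
\[
 B_{s-1}'J_s(h),\qquad s\geq N,\quad h\in V_s\text{ present}.
\]
By Lemma~\ref{lem:expansion} and \eqref{eq:scales}, their total length is at most
\begin{equation}\label{eq:total-length}
 \sum_{s\geq N}6\,|V_s|\,\ell_s/\ell_{s-1}\leq2^{-N}.
\end{equation}
We claim that if $r>n_0$ and $\Phi_rx\neq\Phi_{r-1}x$, then these two points lie in a common arc of $\mathcal J$.

Put $y=B_r^{-1}x$, so that
\[
 \Phi_rx=B_{r-1}'b_r'y,\qquad\Phi_{r-1}x=B_{r-1}'b_ry.
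\]
Since $b_ry\neq b_r'y$, some edge $(i,j)$ of level $r$ is active for exactly one of $a,a'$ and has a nonzero term at $y$. Then $y\in J_{r-1}(i)$. Both $b_r$ and $b_r'$ preserve this arc, so both points lie in $B_{r-1}'J_{r-1}(i)$.

Starting from $i$, apply Lemma~\ref{lem:expansion}(ii) for $a'$ repeatedly, following acting edges to lower levels for as long as possible. The process stops at a present site $h$ of some level $s\leq r-1$ such that $b_s'$ is the identity on $J_s(h)$. Thus
\[
 B_{r-1}'J_{r-1}(i)\subseteq B_s'J_s(h)=B_{s-1}'J_s(h).
\]
It remains to check that $s\geq N$. Otherwise $s<r-1$, and we have followed edges of levels $r-1,\ldots,s+1$. By \eqref{eq:threads}, they belong to one point $z$, which is born for $a'$ by time $s+1\leq N$. Therefore $z$ is born by time $n_0$ in both enumerations, and $z|(r-1)=\lab(i)$. In the enumeration for which $(i,j)$ is active, this edge belongs to a point born by time $r$ whose image in $Z_{r-1}$ is also $\lab(i)$. That point must be $z$. Hence $\lab(j)=z|r$, and $(i,j)$ is active for both enumerations. This contradiction proves the claim.

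For $m>n\geq n_0$, the claim shows that $\Phi_nx$ and $\Phi_mx$ either coincide or lie in a connected union of arcs from $\mathcal J$. Their distance is at most $2^{-N}$ by \eqref{eq:total-length}. The number $n_0$ does not depend on $x$, so the sequence is uniformly Cauchy.
\end{proof}

\begin{proposition}\label{prop:translation}
If $p\in P$ and $a_m'=a_mp$ for all $m$, then $T_a\cong T_{a'}$.
\end{proposition}

\begin{proof}
Take $\gamma_n$, $\beta_n$ and $\psi$ from Lemma~\ref{lem:representatives}(ii). Right multiplication by $\gamma_n$ permutes $\widetilde V_n$. By \eqref{eq:label}, it acts on labels as $p$ does, and it changes weights by at most $n/R_n=2^{-n}$. The sequences $a$ and $a'$ have the same birth times. Consequently
\[
 e=(i,j)\longmapsto e'=(i\gamma_{n-1},\,j\gamma_n)
\]
is a bijection from the edges of level $n$ active for $a$ to those active for $a'$.

We compare the term of $e$ at $x$ with the term of $e'$ at $\psi x$. The two weights in \eqref{eq:amplitude} change by at most $2^{1-n}$ and $2^{-n}$. By bi-invariance and the bound on $d(\beta_n,\gamma_n)$, the three arguments of $\chi$ change by at most $2^{1-n}$, $2^{-n}$ and $2^{1-n}+2^{-n}$. It follows that
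\[
 |w_{e'}(\psi x)-w_e(x)|\leq21\cdot2^{-n}.
\]
The argument of $\Delta_n$ changes by at most $2^{-n}\ell_n$, so its value changes by at most $2^{-n}\ell_{n-1}$. Since $|\Delta_n|\leq2\ell_{n-1}$, the two terms differ by at most $43\cdot2^{-n}\ell_{n-1}$. Each of the two sums has at most one nonzero term. As $\psi$ commutes with vertical translations, the points $b_n'\psi x$ and $\psi b_nx$ lie on one vertical circle, at distance at most $86\cdot2^{-n}\ell_{n-1}$. The Lipschitz bound for $B_{n-1}'$ now gives
\[
 d_0(\Phi_n,\Phi_{n-1})=d_0(B_{n-1}'b_n'\psi,\ B_{n-1}'\psi b_n)\leq86\cdot2^{-n}.
\]
In the same way,
\[
 d_0(\Phi_n^{-1},\Phi_{n-1}^{-1})=d_0(B_{n-1}b_n\psi^{-1},\ B_{n-1}\psi^{-1}b_n')\leq86\cdot2^{-n}.
\]
Lemma~\ref{lem:criterion} completes the proof.
\end{proof}

If $Ap=A'$, then Proposition~\ref{prop:translation} compares $a$ with $(a_mp)_m$, and Proposition~\ref{prop:enumeration} compares this sequence with $a'$. Thus $T_a\cong T_{a'}$.

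\section{Recovering the countable set}\label{sec:recovery}

A conjugacy from $T_a$ to $T_{a'}$ preserves proximality. By Lemma~\ref{lem:minimal}, it descends through the quotient maps $\pi_a$ and $\pi_{a'}$ to a homeomorphism $\psi$ of $M$ satisfying
\begin{equation}\label{eq:descent}
 \psi S=S\psi,\qquad\psi(\Sing_a)=\Sing_{a'}.
\end{equation}
We first express $\psi$ in the stage-$n$ coordinates.

\begin{lemma}\label{lem:finite-stage}
Suppose that $\psi$ satisfies \eqref{eq:descent}. There are $\beta_n\in L$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $z\in A$ there is $z'\in A'$ such that, for all large $n$, the element $o_{z|n}\beta_n$ is within $7\ell_n$ of a site of level $n$ with label $z'|n$.
\item For every $z'\in A'$ there is $z\in A$ such that, for all large $n$, the element $o_{z'|n}\beta_n^{-1}$ is within $7\ell_n$ of a site of level $n$ with label $z|n$.
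\end{enumerate}
\end{lemma}

\begin{proof}
In the toral case, $\psi$ commutes with a minimal translation of $\T^2$, so it is a translation. Hence there are constants $\beta_n$ with $u_n(\psi x)=u_n(x)\beta_n$ for all $x$. For $z\in A$, the point $\psi x_z$ belongs to $\Sing_{a'}$ by Lemma~\ref{lem:singular}(ii). Assertion (i) follows from Lemmas~\ref{lem:singular}(i) and~\ref{lem:representatives}(i). The same argument for $\psi^{-1}$ gives (ii).

Consider the orthogonal case. The function $\theta\circ\psi-\theta$ is continuous and $S$-invariant, so it has a constant value $\theta'$. Write $\psi(0,u)=(\theta',f(u))$. For $z\in A$, the point $\psi x_z$ is singular and lies over $\theta'$. All sites have $t$-coordinate zero, so Lemma~\ref{lem:singular}(i) and \eqref{eq:phase-window} give $\|q_{n-1}\theta'\|<\ell_{n-1}$ for large $n$. Therefore $G_n(\theta')$ converges to some $G_\infty\in L$, and
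\begin{equation}\label{eq:limit-frame}
 d(G_n(\theta'),G_\infty)\leq2\ell_n\quad\text{for large }n.
\end{equation}

Fix $\varphi\in[0,1)$, and let $n$ tend to infinity in one residue class modulo $4$, so that $g_n$ is a fixed homomorphism $g$. Choose $0\leq r_n<q_n$ such that $\delta_n=r_n\alpha_n$ is within $1/q_n$ of $\varphi/q_{n-1}$. Then $Q_{n-1}\|\delta_n\|\to0$ and $q_{n-1}\delta_n\to\varphi$. By \eqref{eq:circle-action},
\[
 S_n^{r_n}(\theta,u)=\bigl(\theta+\delta_n,\ G_{n-1}(\theta+\delta_n)\,g(q_{n-1}\delta_n)\,G_{n-1}(\theta)^{-1}u\bigr).
\]
Together with \eqref{eq:orbits}, this gives
\[
 S^{r_n}(0,u)\longrightarrow(0,g(\varphi)u),\qquad
 S^{r_n}(\theta',u)\longrightarrow(\theta',G_\infty g(\varphi)G_\infty^{-1}u).
\]
Since $\psi$ commutes with $S^{r_n}$, the map $u\mapsto G_\infty^{-1}f(u)$ commutes with left multiplication by $g(\varphi)$. By \eqref{eq:euler}, it commutes with every left multiplication. Thus, for some $\beta\in L$,
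\begin{equation}\label{eq:fibre-map}
 \psi(0,u)=(\theta',G_\infty u\beta)\qquad(u\in L).
\end{equation}
It follows from \eqref{eq:limit-frame} and Lemma~\ref{lem:representatives}(i) that $u_n(\psi x_z)$ is within $3\ell_n$ of $o_{z|n}\beta$ for large $n$. Lemma~\ref{lem:singular} now gives (i) with $\beta_n=\beta$. Taking $t$-coordinates in (i) shows that $t(\beta)=0$.

Applying the same argument to $\psi^{-1}$ gives an element $\beta'$, with $t(\beta')=0$, that satisfies (ii) in place of $\beta_n^{-1}$. We must show that $\beta'=\beta^{-1}$. Write $\tau_v$ for right translation by $v\in L$. By \eqref{eq:fibre-map}, the identity
\[
 \psi\tau_v=\tau_{\beta^{-1}v\beta}\,\psi
\]
holds over $\theta=0$. Both sides commute with $S$, so it holds everywhere by minimality. The analogous identity holds for $\psi^{-1}$ and $\beta'$. Composing the two shows that $\beta\beta'$ is central in $L$. As $\SO(3)$ has trivial centre and $t(\beta\beta')=0$, we obtain $\beta\beta'=1$.
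\end{proof}

\begin{proposition}\label{prop:recovery}
If $\psi$ satisfies \eqref{eq:descent}, then $Ap=A'$ for some $p\in P$.
\end{proposition}

\begin{proof}
Take $(\beta_n)_n$ from Lemma~\ref{lem:finite-stage}, and fix distinct points $z,\bar z\in A$. For large $n$ we have $z|n\neq\bar z|n$, and there are sites $o_\lambda\gamma$ and $o_{\bar\lambda}\bar\gamma$ within $7\ell_n$ of $o_{z|n}\beta_n$ and $o_{\bar z|n}\beta_n$, respectively. The elements
\[
 o_{z|n}^{-1}\,o_\lambda\gamma\qquad\text{and}\qquad o_{\bar z|n}^{-1}\,o_{\bar\lambda}\bar\gamma
\]
belong to $D_n$ and are both within $7\ell_n$ of $\beta_n$. They are equal by \eqref{eq:separation}. The exponent sum of the letter $o_{z|n}$ in the second is nonnegative, which forces $\lambda=z|n$ in the first. Writing $\gamma_n=\gamma$, we conclude that for all large $n$,
\begin{equation}\label{eq:words}
 \gamma_n\in F_n,\qquad|\gamma_n|<R_n,\qquad d(\beta_n,\gamma_n)\leq7\ell_n.
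\end{equation}
Let $p$ be a cluster point of $(\rho(\gamma_n))_n$ in the compact group $P$.

Now let $z\in A$ be arbitrary, and take $z'\in A'$ from Lemma~\ref{lem:finite-stage}(i). By \eqref{eq:words}, for large $n$ the site $o_{z|n}\gamma_n$ is within $14\ell_n$ of a site with label $z'|n$. The two sites coincide by \eqref{eq:separation}, so
\[
 (z|n)\,\rho(\gamma_n)=z'|n.
\]
Project this equality to a fixed level, and let $n$ tend to infinity along a subsequence on which $\rho(\gamma_n)\to p$. This gives $zp=z'$. Hence $Ap\subseteq A'$. Lemma~\ref{lem:finite-stage}(ii), used with the words $\gamma_n^{-1}$, gives $A'p^{-1}\subseteq A$ in the same way.
\end{proof}

Proposition~\ref{prop:recovery} and Section~\ref{sec:invariance} establish \eqref{eq:main}. Continuity and minimality were proved in Section~\ref{sec:family}, so Theorem~\ref{thm:realization} follows. Combining its orthogonal case with Propositions~\ref{prop:graphs} and~\ref{prop:benchmarks} proves Theorem~\ref{thm:graphs}.

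\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Apply the toral case to the action in Proposition~\ref{prop:trees}. Choose a translation $\tau$ of $\T^{d-2}$, trivial if $d=2$, such that $S\times\tau$ is minimal. The map $\pi_a\times\id$ is a factor map from $T_a\times\tau$ to $S\times\tau$. The proof of Lemma~\ref{lem:minimal} applies to it unchanged. Thus $T_a\times\tau$ is minimal, and its proximal pairs are the pairs in a common fibre.

If $Ap=A'$ for some $p$, then $T_a\times\tau\cong T_{a'}\times\tau$. Conversely, a conjugacy between these products descends to a homeomorphism commuting with $S\times\tau$, hence to a translation of $\T^d$. This translation carries $\Sing_a\times\T^{d-2}$ onto $\Sing_{a'}\times\T^{d-2}$. Its first two coordinates satisfy \eqref{eq:descent}, so Proposition~\ref{prop:recovery} gives $p$ with $Ap=A'$. The complete analytic set of Proposition~\ref{prop:trees} therefore reduces continuously to conjugacy on $\Min^\infty(\T^d)$, which is analytic.

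Finally, every invariant probability measure of $T_a\times\tau$ projects to Lebesgue measure, the only invariant probability measure of $S\times\tau$. By Lemma~\ref{lem:minimal}, almost every fibre of $\pi_a\times\id$ is a single point. The invariant measure is therefore unique.
\end{proof}

\section{Limitations}

Theorem~\ref{thm:torus} determines the descriptive complexity of the set of conjugate pairs, while Theorem~\ref{thm:graphs} is a lower bound for the Borel reducibility degree. We do not determine that degree exactly on any manifold of dimension at least two. The symmetries of a toral base commute, so on tori our method handles only abelian $P$. It does not decide whether $\ES$ reduces to conjugacy on $\Min^\infty(\T^2)$. The frequencies $\alpha_n$ converge very rapidly, and the argument gives no information about real analytic diffeomorphisms or Diophantine rotation vectors.

\end{document}
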